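\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ub}{\underline{b}}
\newcommand{\uu}{\underline{u}}
\newcommand{\uX}{\underline{X}}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lema}[defi]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[A Wiener Criterion for Uniqueness]{A Wiener Criterion for Uniqueness in Scalar
Equations with Stable Noise and Dominating Drift.}
\author{Claude}
\date{Autonomous unpublished manuscript}


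\begin{abstract}
We determine all bounded, uniformly continuous drifts $b$ on the line, and all starting
points, for which $dX = b(X)dt + dZ$ has a unique solution, where $Z$ is a symmetric stable
process of index $\alpha < 1$. Since the example of Tanaka, Tsuchiya and Watanabe it has been
known that uniqueness can fail, because the drift may dominate the jumps even near its zeros.
We measure this domination by the size of an optimal barrier, and show that this size is
comparable to an explicit capacity. Uniqueness is then equivalent to two Wiener-type tests,
one at the starting point and one at quasi every zero of $b$. Although the generator is
linear, the relevant capacity is a nonlinear one, with exponent $p = 3/2$.
\end{abstract}

\maketitle

\section{Introduction.}

Let $\alpha \in (0,1)$, let $b: \R \to \R$ be bounded and uniformly continuous, and let
$(Z_t)_t$ be the symmetric $\alpha$-stable process with generator
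\begin{equation*}
\I[\phi](x) = \alpha \int_\R [\phi(x + z) - \phi(x)] |z|^{-(1 + \alpha)} dz.
\end{equation*}
The problem studied here is to decide for which $b$ and $x$ the equation
\begin{equation}\label{sde}
X_t = x + \int_0^t b(X_s) ds + Z_t, \quad t \geq 0,
\end{equation}
has only one solution.

For two neighboring scalar equations such questions have complete answers. The solutions of
$\dot X = b(X)$ were classified by Binding~\cite{Binding}. For equations with multiplicative
noise and no drift there is the criterion of Engelbert and Schmidt~\cite{ES}, carried over to
stable noise of index $\alpha < 1$ by Baguley, D\"oring and Kyprianou~\cite{BDK}. These results
rest on changes of time, which do not apply to~\eqref{sde}.

The study of~\eqref{sde} goes back to Tanaka, Tsuchiya and Watanabe~\cite{TTW}. They proved
uniqueness for nondecreasing $\gamma$-H\"older drifts with $\gamma > 1 - \alpha$, and
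nonuniqueness at $x = 0$ for $b(y) = \sign(y)|y|^\gamma$ with $\gamma < 1 - \alpha$.
Kulik~\cite{Kulik} obtained uniqueness in law for $\gamma > 1 - \alpha$ in any dimension and
without monotonicity, and Zhao~\cite{Zhao} reached $\gamma = 1 - \alpha$ for drifts with small
H\"older seminorm. We refer to~\cite{Priola},~\cite{CZZ} for strong solutions in higher
dimensions and to~\cite{Li-Zhao} for the latest Schauder estimates. These works give sufficient
conditions in terms of the regularity of $b$. To our knowledge, no necessary and sufficient
condition on the drift was available.

That a transversal drift dominates the jumps is the idea with which Topp~\cite{Topp} treats Dirichlet problems of order $\alpha < 1$.
Let $d$ be the distance to the boundary. He localizes the equation by discarding the jumps
that leave the domain, at the price of a source term of size $d^{-\alpha}$. When the drift points
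strictly inwards, this term is absorbed by the \textsl{bounded} barrier $d^{1 - \alpha}$, and at
small scales only transport remains. In the setting of~\eqref{sde}, the same barrier says that a
trajectory starting just to the right of a point is likely to escape before any jump takes it
back across that point.

We look for such domination at the zeros of $b$, where there is no transversality and where $b$ may
change sign infinitely often. For an interval $I$, we ask for the least oscillation of a
nondecreasing function $\psi$ with
\begin{equation}\label{barrierintro}
b \psi' + \I[\psi] \geq 1 \quad \mbox{in} \ I.
\end{equation}
The drift dominates in $I$ when this number is much smaller than $|I|^\alpha$, the time the noise
needs to leave $I$. We compute the number up to constants, for every $b$. Small barriers produce
nonuniqueness. Conversely, if uniqueness fails, we localize the resolvent equation
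and find that its solution itself provides small barriers.

The computation borrows from the theory of analytic capacity. On the line, $\I[\psi]$ is a signed
Riesz transform of $\psi'$. Prat~\cite{Prat} observed that Melnikov's symmetrization~\cite{Melnikov}
of this kernel is positive when $\alpha < 1$, and Mateu, Prat and Verdera~\cite{MPV} identified
the associated capacity by means of Wolff potentials. We need one-sided versions of their
result in the presence of a drift of variable sign, and we prove these directly.

\medskip
\noindent
{\bf Organization of the Paper.} Section~\ref{results} states the criterion and some consequences.
Section~\ref{notation} fixes the notion of solution and lists the facts quoted from potential
theory. Section~\ref{technical} concerns the signed Riesz transform. The optimal barriers are found
in section~\ref{barriers}, and section~\ref{defect} examines the resolvents of the extremal
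solutions near the zeros of $b$. The main results are proved in section~\ref{proofs}. An example
and some comments follow in section~\ref{remarks}, and a routine lemma is left to the Appendix.


\section{Assumptions and Main Results.}
\label{results}

Nothing is assumed on $b$ beyond boundedness and uniform continuity. We write $N = \{ b = 0 \}$
and $B_r(x) = (x - r, x + r)$. The \textsl{Wolff potential} of a finite measure $\mu \geq 0$ and
the \textsl{capacity} of a Borel set $E$ are
\begin{equation*}
\W[\mu](x) = \int_0^\infty \Big( \frac{\mu(B_r(x))}{r^\alpha} \Big)^2 \frac{dr}{r}, \qquad
\Capa(E) = \sup \{ \mu(E) : \W[\mu] \leq 1 \ \mbox{in} \ \R \}.
\end{equation*}

We identify a function $\rho$ with the measure $\rho \, dx$. The \textsl{crossing capacities} of
a bounded open interval $I$ are
\begin{equation}\label{defC}
\CC_\pm(I) = \sup \Big\{ \int_I \rho \ : \ 0 \leq \rho \in L^1(I), \ \ \pm b \rho \leq 1, \ \
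\W[\rho] \leq 1 \Big\}.
\end{equation}
Without the last constraint, $\CC_+(I)$ would be $\int_I dy/b_+(y)$, the time the drift alone
needs to cross $I$ from left to right. The last constraint accounts for the help given by the
jumps.

The first condition concerns the starting point:
\begin{equation}\tag{{\bf B}$_x$}\label{B}
\int_0^1 \frac{\CC_+((x, x + r)) + \CC_-((x - r, x))}{r^\alpha} \, \frac{dr}{r} = \infty.
\end{equation}
It excludes \textsl{branching}, that is, escape from $x$ in both directions. For the second
condition we introduce the Borel set
\begin{equation*}
\D = \Big\{ y \in N \ : \ \int_0^1
\Big( \frac{\min \{ \CC_+(B_r(y)), \CC_-(B_r(y)) \}}{r^\alpha} \Big)^2 \frac{dr}{r} < \infty \Big\}
\end{equation*}
of zeros near which the drift still dominates, and we require
\begin{equation}\tag{{\bf D}}\label{D}
\Capa(\D) = 0.
\end{equation}
It excludes \textsl{delay}, that is, the freedom to slow down while passing through $N$.

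For~\eqref{sde}, uniqueness in law, pathwise uniqueness and uniqueness for almost every path of
$Z$ are equivalent (see section~\ref{notation}). When they hold, we call the equation
\textsl{well posed at} $x$.

\begin{teo}\label{teo1}
Let $\alpha \in (0,1)$, let $b$ be bounded and uniformly continuous, and let $x \in \R$.
Then~\eqref{sde} is well posed at $x$ if and only if~\eqref{B} and~\eqref{D} hold.
\end{teo}

The tests are easy to evaluate in concrete classes. In the first one below, the noise restores
uniqueness exactly when the zero set has no capacity.

\begin{cor}\label{cor1}
Assume $b \geq 0$ and $1/b \in L^1_{loc}(\R)$. If $\Capa(N) = 0$, then~\eqref{sde} is well posed
at every point. If $\Capa(N) > 0$, it is well posed at no point.
\end{cor}

The second class is that of~\cite{TTW}.

\begin{cor}\label{cor2}
Assume $b$ is nondecreasing. Then uniqueness fails at $x$ if and only if $b(x) = 0$ and
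$\int_{-1}^1 |h|^{-\alpha} |b(x + h)|^{-1} dh < \infty$.
\end{cor}

A further by-product is the analogue of Osgood's condition. It allows
$\omega(r) = K r^{1 - \alpha} \log(1/r)$ near $0$ with any $K$, and so it contains the H\"older
conditions recalled above.

\begin{cor}\label{cor3}
Let $\omega$ be continuous and nondecreasing on $[0, \infty)$, vanishing exactly at $0$. If
$\int_0^1 r^{-\alpha} \omega(r)^{-1} dr = \infty$ and $|b(y)| \leq \omega(|y - z|)$ for all
$y \in \R$ and $z \in N$, then~\eqref{sde} is well posed at every point. If the integral is finite,
uniqueness fails at $0$ for $b(y) = \sign(y) \, \omega(\min \{ |y|, 1 \})$.
\end{cor}


\section{Notation and Notion of Solution.}
\label{notation}

\subsection{Basic Notation.}
Measures are finite and nonnegative, and $\|\mu\| = \mu(\R)$. The constants $c, C > 0$ depend only
on $\alpha$. We denote by $\eta_\epsilon$ a standard mollifier supported in $(-\epsilon, \epsilon)$,
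and we set
\begin{equation*}
k(x) = \sign(x) |x|^{-\alpha}, \qquad T\mu = k * \mu \in L^1_{loc}(\R).
\end{equation*}
If $\rho \in L^1 \cap L^\infty$, then $T\rho$ is continuous and vanishes at infinity, and
\begin{equation}\label{anti}
\int \rho \, T\mu \, dx = - \int T\rho \, d\mu.
\end{equation}
Writing $\phi(x + z) - \phi(x)$ as an integral of $\phi'$ and using Fubini's theorem, we get
\begin{equation}\label{IT}
\I[\phi] = - T\phi' \quad \mbox{for} \ \phi \in C^1_b(\R) \ \mbox{with} \ \phi' \in L^1.
\end{equation}

\subsection{Capacities.}
By Wolff's inequality, on sets of diameter at most $2$ our $\Capa$ is comparable to the Bessel
capacity $C_{s,p}$ with $p = 3/2$ and $s = 2(1 - \alpha)/3$. We quote two facts about it,
see~\cite{HW} and~\cite[Sections 4.5 and 6.3]{AH}.
\begin{itemize}
\item[(P1)] For every finite measure $\mu$, the set $\{ \W[\mu] = \infty \}$ has zero capacity.
\item[(P2)] (Kellogg property.) For every closed set $E$, the points $y \in E$ such that
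$\int_0^1 (r^{-\alpha} \Capa(E \cap B_r(y)))^2 \, dr/r < \infty$ form a set of zero capacity.
\end{itemize}

The remaining properties are elementary. The capacities $\Capa$ and $\CC_\pm$ are monotone and
countably subadditive, and $\CC_\pm$ ignores Lebesgue null sets. Since $\W[\mu] \leq 1$ implies
$\mu(B_r(x)) \leq C r^\alpha$, points have zero capacity and
\begin{equation}\label{upper}
\CC_\pm(I) \leq \Capa(I) \leq C |I|^\alpha, \qquad \CC_\pm(I) \leq \int_I \frac{dy}{b_\pm(y)},
\end{equation}
where $b_\pm = \max \{ \pm b, 0 \}$. If $M \geq 0$ and $\pm b \leq M$ on a set $G \subset I$ with
$|G| \geq |I|/2$, then a multiple of $\one_G$ in~\eqref{defC} gives
\begin{equation}\label{lower}
\CC_\pm(I) \geq c \min \{ |I|^\alpha, |I|/M \}.
\end{equation}
Finally, $\W$ is convex and commutes with translations, so the bound $\W \leq 1$ survives
mollification. By truncation, mollification and the continuity of $b$, the supremum
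in~\eqref{defC} may therefore be taken over $\rho \in C_c^\infty(I)$. In particular,
$\CC_\pm(B_r(y))$ is lower semicontinuous in $(y, r)$.

\subsection{Notion of Solution.}
For a fixed path of $Z$, equation~\eqref{sde} is an ordinary differential equation for $X - Z$.
Call $\beta$ \textsl{regular} if it is smooth and $\beta, \beta'$ are bounded, and denote by
$X^\beta(x)$ the unique solution with drift $\beta$. Put $\delta_n = 2^{-n}$ and fix regular drifts
with
\begin{equation*}
b - 2\delta_n \leq \ub_n \leq b - \delta_n, \qquad b + \delta_n \leq \bar b_n \leq b + 2\delta_n.
\end{equation*}
By comparison for ordinary differential equations, $X^{\ub_n}(x)$ increases with $n$,
$X^{\bar b_n}(x)$ decreases, and every solution of~\eqref{sde} lies between them. After subtracting
$Z$, these paths are equi-Lipschitz. Hence they converge locally uniformly to a minimal solution
$\uX(x)$ and a maximal solution $\bar X(x)$, both adapted to $Z$.

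\begin{defi}{\bf (Well-Posedness)}
Equation~\eqref{sde} is well posed at $x$ if $\uX(x) = \bar X(x)$ almost surely.
\end{defi}

Ordered random variables with the same law coincide, so this is equivalent to each of the three
notions of uniqueness in section~\ref{results}. The use of extremal solutions comes from~\cite{TTW}.
If~\eqref{sde} is well posed at $x$ and $x_n \to x$, then by the Arzel\`a--Ascoli theorem
$X^{\ub_n}(x_n)$ and $X^{\bar b_n}(x_n)$ converge to its solution locally uniformly, almost surely.

Since $Z$ has finite variation, Dynkin's formula for $X^\beta$ holds for all functions in $C^1_b$.
Note also that $-X$ solves an equation of the same type with drift $-b(-\,\cdot)$. This
\textsl{reflection} exchanges the roles of $\CC_+$ and $\CC_-$.

Finally, we fix $f(x) = (1 + e^{-x})^{-1}$. The next lemma is proved in the Appendix.

\begin{lema}\label{resolvent}
For regular $\beta$, the function $R_\beta(x) = \int_0^\infty e^{-t} \E f(X^\beta_t(x)) dt$ belongs to
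$C^1_b$. It is nondecreasing in $x$ and in $\beta$, tends to $0$ at $-\infty$ and to $1$ at
$+\infty$, and satisfies
\begin{equation*}
T R_\beta' = \beta R_\beta' + f - R_\beta \quad \mbox{in} \ \R.
\end{equation*}
\end{lema}


\section{Preliminary Technical Results.}
\label{technical}

For nonnegative $\rho, v \in L^1 \cap L^\infty$, define
\begin{equation}\label{defS}
S[\rho, v] = T\rho \, Tv - T(\rho \, Tv + v \, T\rho).
\end{equation}
For the Hilbert transform, this expression equals $\rho v$ by Cotlar's identity~\cite{Cotlar}.
Here it is a positive nonlocal form, by the observation of~\cite{Prat}.

\begin{lema}\label{lemaS}
$S[\rho, v]$ is nonnegative and nondecreasing in $\rho$ and in $v$, and
$c \, \W[\rho] \leq S[\rho, \rho] \leq C \, \W[\rho]$. Moreover, if $P = 1 - T\rho$, $Q = 1 + Tv$ and
$s = \rho Q - v P$, then
\begin{equation}\label{product}
Ts + PQ + S[\rho, v] = 1, \qquad \int s = \int \rho - \int v.
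\end{equation}
\end{lema}

\noindent
{\bf Proof:} By Fubini's theorem, $S[\rho, v](x) = \iint p(x,y,z) \rho(y) v(z) dy dz$, with
\begin{equation*}
p(x,y,z) = k(x - y)k(x - z) + k(y - x)k(y - z) + k(z - x)k(z - y).
\end{equation*}
Let $l_1 \leq l_2$ be the two gaps between the three points, and let $l = l_1 + l_2$. Then
\begin{equation*}
p = \frac{l_1^\alpha + l_2^\alpha - l^\alpha}{(l_1 l_2 l)^\alpha}.
\end{equation*}
Since $0 \leq l^\alpha - l_2^\alpha \leq \alpha l_2^{\alpha - 1} l_1 \leq \alpha l_1^\alpha$, we have
$(1 - \alpha) l^{-2\alpha} \leq p \leq 2 l^{-2\alpha}$. Now $l$ is comparable to
$\max \{ |x - y|, |x - z| \}$, and
\begin{equation*}
\iint \max \{ |x - y|, |x - z| \}^{-2\alpha} \rho(y) \rho(z) dy dz = 2\alpha \, \W[\rho](x).
\end{equation*}
This proves the first assertions. For~\eqref{product}, write $s = \rho - v + \rho Tv + v T\rho$ and
use~\eqref{defS} and~\eqref{anti}.
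\qed

\medskip

The next lemma turns a bound on the Wolff potential into a one-sided bound on the Riesz transform.

\begin{lema}\label{lemah}
Let $0 \leq w \in C_c^\infty(\R)$ and $e \in \{ -1, 1 \}$. There exists a smooth bounded function
$h > 0$ such that
\begin{equation*}
h = 1 + e \, T(wh) \quad \mbox{in} \ \R, \qquad \int w h^2 = \int w h.
\end{equation*}
If $\W[w] \leq 1$, then $\int wh \geq c \int w$.
\end{lema}

\noindent
{\bf Proof:} The operator $T$ commutes with derivatives. It maps uniformly bounded functions with a
fixed compact support to functions that are uniformly $(1 - \alpha)$-H\"older and decay uniformly.
Hence $h \mapsto T(wh)$ is compact on $C^m_b$ for every $m$. If $t \in \R$ and $h = t \, T(wh)$, then
$\int w h^2 = 0$ by~\eqref{anti}, so $wh = 0$ and $h = 0$. By the Fredholm alternative,
$h_t = 1 + t \, T(w h_t)$ has a unique solution in $C_b$. It is smooth, tends to $1$ at infinity and
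depends continuously on $t$ in $C_b$.

We have $h_0 = 1$. If $h_e$ is not positive, there is a first $t \neq 0$ between $0$ and $e$ for which
$h_t$ has a zero $x_0$, and then $h_t \geq 0$. The function $\rho = w h_t \geq 0$ vanishes at $x_0$. It
is not identically zero, since $h_t \not\equiv 1$. So $\I[\rho](x_0) > 0$, and~\eqref{IT} gives
$h_t'(x_0) = -t \, \I[\rho](x_0) \neq 0$. This is impossible at a minimum. Thus $h = h_e > 0$.

Multiplying the equation by $wh$ and using~\eqref{anti} gives $\int w h^2 = \int wh$. Multiplying it
by $w$ gives
\begin{equation*}
\int w = \int wh (1 + e \, Tw) \leq \Big( \int wh \Big)^{1/2} \Big( \int w + \int w (Tw)^2 \Big)^{1/2},
\end{equation*}
where we used $\int w \, Tw = 0$. By~\eqref{defS} and~\eqref{anti},
$3\int w (Tw)^2 = \int w S[w,w]$, and this is at most $C \int w$ when $\W[w] \leq 1$.
\qed

\medskip

We also need the converse passage.

\begin{lema}\label{lemaextract}
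Let $a \geq 0$ be a function on $\R$, let $e \in \{ -1, 1 \}$, and let $0 \leq \rho \in C_c^\infty(\R)$
satisfy $a \rho + e \, T\rho \leq 1$ in $\R$. Then there is a continuous function
$0 \leq \rho^* \leq \rho$ with
\begin{equation*}
a \rho^* \leq 1, \qquad \W[\rho^*] \leq 1, \qquad \int \rho^* \geq c \int \rho.
\end{equation*}
\end{lema}

\noindent
{\bf Proof:} Changing $x$ into $-x$, we may assume $e = 1$. Replacing $\rho$ by $\rho/2$, we may
assume that $P = 1 - T\rho$ satisfies $P \geq 1/2 + a\rho$. Put $w = \rho/P$, so that $aw \leq 1$.
Lemma~\ref{lemah} gives $Q > 0$ such that $Q = 1 + Tv$, where $v = wQ$. Since $\rho Q - vP = 0$,
identity~\eqref{product} yields
\begin{equation*}
PQ + S[\rho, v] = 1, \qquad \int v = \int \rho.
\end{equation*}
Let $g = \min \{ \rho, v \} = w \min \{ P, Q \}$. From $PQ \leq 1$ we get $ag \leq 1$, and from
$S[g,g] \leq 1$ we get $\W[g] \leq C$. Moreover, $\min \{ P, Q \} \geq Q - Q^2/(4P) \geq Q - Q^2/2$ and
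$\int w Q^2 = \int wQ$. Hence $\int g \geq \frac12 \int \rho$, and $\rho^* = cg$ has the required
properties.
\qed

\begin{cor}\label{corextract}
Let $\sigma \neq 0$ be a measure such that $T\sigma$ is bounded above almost everywhere. Then every
Borel set of full $\sigma$-measure has positive capacity.
\end{cor}

\noindent
{\bf Proof:} Take $\chi \in C_c^\infty$ with $0 \leq \chi \leq 1$ and $\chi \sigma \neq 0$. The kernel
$(\chi(y) - \chi(x)) k(x - y)$ is bounded, so $T(\chi \sigma) - \chi T\sigma$ is bounded. Multiplying
$\sigma$ by a constant, we may assume $T(\chi \sigma) \leq 1$. Apply Lemma~\ref{lemaextract} with
$a = 0$ to $(\chi \sigma) * \eta_\epsilon$, and take a weak limit point $\sigma^*$ of the resulting
functions as $\epsilon \to 0$. Then $0 \neq \sigma^* \leq \sigma$, and $\W[\sigma^*] \leq 1$ by Fatou's
lemma.
\qed


\section{Optimal Barriers.}
\label{barriers}

\subsection{Barriers and Crossing Capacities.}
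With $\nu = \psi'$, inequality~\eqref{barrierintro} reads $b\nu - T\nu \geq 1$. We allow $\nu$ to be a
measure and understand such inequalities in the sense of distributions. In this section $I$ is a
bounded open interval.

\begin{prop}\label{propweak}
Let $e \in \{ -1, 1 \}$. If a measure $\nu$ satisfies $\pm b \nu + e \, T\nu \geq 1$ in $I$, then
$\CC_\pm(I) \leq C \|\nu\|$, with the same choice of sign.
\end{prop}

\noindent
{\bf Proof:} Let $w \in C_c^\infty(I)$ be admissible for $\CC_\pm(I)$. Take $h$ from
Lemma~\ref{lemah} and put $\rho = wh$. Then $\pm b\rho - e \, T\rho \leq h - e \, T\rho = 1$ in $\R$.
Testing the hypothesis with $\rho$, we obtain
\begin{equation*}
c \int w \leq \int \rho \leq \int (\pm b \rho - e \, T\rho) d\nu \leq \|\nu\|.
\end{equation*}
The supremum over $w$ gives the result.
\qed

\begin{prop}\label{propbarrier}
There exists a measure $\nu$ on $\R$ such that $b\nu - T\nu \geq 1$ in $I$ and
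$\|\nu\| \leq C \, \CC_+(I)$.
\end{prop}

Observe that $\CC_+(I)$ depends only on $b_+$. Part of the statement is thus that an adverse drift,
however strong, costs only a constant factor more than a vanishing one.

\medskip
\noindent
{\bf Proof:} We first claim that, for $0 \leq \rho \in C_c^\infty(I)$,
\begin{equation}\label{primal}
b \rho + T\rho \leq 1/2 \ \mbox{in} \ \R \quad \Longrightarrow \quad \int \rho \leq C \, \CC_+(I).
\end{equation}
Put $P = 1 - T\rho \geq 1/2 + b\rho$. For small $\delta > 0$, choose a smooth positive function $\zeta$
with $\zeta(t) \geq t$ for all $t$, $\zeta(t) = t$ for $t \geq 1/4$, and $\zeta(t) \leq \delta$ for
$t \leq 0$. Let $w = \rho/\zeta(P)$, and use Lemma~\ref{lemah} to find $Q > 0$ with $Q = 1 + Tv$, where
$v = wQ$.

Where $b > 0$ we have $w = \rho/P$, so $b_+ w \leq 1$ everywhere. Therefore
$b_+ v - Tv \leq Q - Tv = 1$, and Lemma~\ref{lemaextract} gives
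\begin{equation}\label{massv}
\int v \leq C \, \CC_+(I).
\end{equation}

Next consider $s = \rho Q - vP = Q(\rho - wP) \geq 0$. It vanishes where $P \geq 1/4$. So it is
supported in $K = \{ b\rho \leq -1/4 \}$, a compact subset of $I \cap \{ b < 0 \}$ which does not depend
on $\delta$. Where $P < 0$ we have $2 \|b\|_\infty \rho \geq 1$, $w \geq \rho/\delta$ and $s \geq -wPQ$.
Consequently $-PQ \leq 2\delta \|b\|_\infty s$ in $\R$, and~\eqref{product} gives
\begin{equation*}
Ts \leq 1 + 2 \delta \|b\|_\infty s, \qquad \int s = \int \rho - \int v \leq \int \rho.
\end{equation*}
Fix $\epsilon$ such that $K + [-\epsilon, \epsilon] \subset I \cap \{ b < 0 \}$, and then $\delta$ such
that $2\delta \|b\|_\infty \|\eta_\epsilon\|_\infty \int \rho \leq 1$. Then $T(s * \eta_\epsilon) \leq 2$
and $b_+ \cdot (s * \eta_\epsilon) = 0$. Lemma~\ref{lemaextract} gives $\int s \leq C \, \CC_+(I)$.
Together with~\eqref{massv}, this proves~\eqref{primal}.

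We conclude by duality, in the manner of~\cite{DO}. Write $L\rho = b\rho + T\rho \in C_0(\R)$. If
$\rho \not\equiv 0$, then $L\rho > 0$ to the right of the support of $\rho$. So by homogeneity
\eqref{primal} gives $\int \rho \leq H \sup L\rho$, with $H = 2C \, \CC_+(I)$. It follows that
\begin{equation*}
q(g) = \inf \Big\{ H \sup (g + L\rho) - \int \rho \ : \ 0 \leq \rho \in C_c^\infty(I) \Big\}
\end{equation*}
is a sublinear functional on $C_0(\R)$, with $-H \sup(-g) \leq q(g) \leq H \sup g$. By the Hahn--Banach
theorem there is a linear functional $\nu \leq q$. The bound $\nu(g) \leq H \sup g$ shows that $\nu$ is
a nonnegative measure with $\|\nu\| \leq H$. Finally, $q(-L\rho) \leq -\int \rho$ gives
$\int L\rho \, d\nu \geq \int \rho$. By~\eqref{anti}, this is the desired inequality.
\qed

\subsection{Passage Through an Interval.}

\begin{prop}\label{proppassage}
Let $a_1 < y < a_2$ with $[a_1, a_2] \subset I$. Let $X = X^{\bar b_n}(y)$, and let $\tau$ be its exit
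time from $(a_1, a_2)$. Then, for every $n$,
\begin{equation*}
\E \tau \leq C \, \CC_+(I), \qquad \PP(X_\tau \leq a_1) \leq C (y - a_1)^{-\alpha} \CC_+(I).
\end{equation*}
\end{prop}

\noindent
{\bf Proof:} Take $\nu$ from Proposition~\ref{propbarrier}, and let $\psi$ be a primitive of
$\nu * \eta_\epsilon$. Since $\bar b_n \geq b + \delta_n$, for small $\epsilon$ we have
\begin{equation*}
\bar b_n \psi' + \I[\psi] \geq (b\nu - T\nu) * \eta_\epsilon \geq 1 \quad \mbox{in} \ [a_1, a_2].
\end{equation*}
The oscillation of $\psi$ is $\|\nu\|$, so Dynkin's formula gives the first estimate.

Let $d = y - a_1$ and $G = (a_1, y) \cap \{ b > 0 \}$. If $|G| \leq d/2$, then
$\CC_+(I) \geq c d^\alpha$ by~\eqref{lower}, and the second estimate is trivial. Otherwise there is a
smooth $\chi$, increasing from $0$ to $1$, with $\chi'$ supported in $G$ and $\chi' \leq 4/d$. Then
$\bar b_n \chi' \geq 0$ and $|\I[\chi]| \leq C d^{-\alpha}$. Since $\chi(y) = 1$ and $\chi = 0$ on
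$(-\infty, a_1]$, we get
$\PP(X_\tau \leq a_1) \leq 1 - \E \chi(X_\tau) \leq C d^{-\alpha} \E \tau$.
\qed


\section{Behavior of the Resolvents Near the Zeros of the Drift.}
\label{defect}

\subsection{The Defect Measure.}
With the notation of Lemma~\ref{resolvent}, put
\begin{equation*}
\bar u_n = R_{\bar b_n}, \quad \uu_n = R_{\ub_n}, \quad F_n = R_{-\ub_n}, \qquad
v_n = \bar u_n', \quad \rho_n = F_n'.
\end{equation*}
Reversing the drift in $F_n$ is a form of Siegmund's duality~\cite{Siegmund}. The first three
sequences converge monotonically to nondecreasing functions $\bar u$, $\uu$ and $F$. These lie between
the resolvents of two constant drifts, so they have limits $0$ and $1$ at $\mp\infty$. Hence $v_n$ and
$\rho_n$ converge weakly to the probability measures $\nu = \bar u'$ and $\mu = F'$. Since $f$ is
strictly increasing and
\begin{equation*}
\bar u(x) - \uu(x) = \int_0^\infty e^{-t} \, \E [ f(\bar X_t(x)) - f(\uX_t(x)) ] dt,
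\end{equation*}
equation~\eqref{sde} is well posed at $x$ if and only if $\bar u(x) = \uu(x)$.

The functions $A_n = f - F_n$ and $\hat A_n = f - \bar u_n$ take values in $[-1, 1]$, and
\begin{equation}\label{eqn}
T\rho_n = A_n - \ub_n \rho_n, \qquad T v_n = \hat A_n + \bar b_n v_n.
\end{equation}
With $A = f - F$ and $\hat A = f - \bar u$, we obtain in the sense of distributions
\begin{equation}\label{eqlimit}
T\mu = A - b\mu, \qquad T\nu = \hat A + b\nu.
\end{equation}

Define $\sigma_n = (\bar b_n - \ub_n) \rho_n v_n \geq 0$. By~\eqref{eqn},
\begin{equation}\label{sigman}
\sigma_n = \rho_n T v_n + v_n T\rho_n - \hat A_n \rho_n - A_n v_n.
\end{equation}
Thus, for bounded Lipschitz $\phi$,
\begin{equation}\label{weak}
\int \phi \sigma_n = \iint (\phi(y) - \phi(z)) k(y - z) \rho_n(y) v_n(z) dy dz
- \int \phi \, (\hat A_n \rho_n + A_n v_n).
\end{equation}
The kernel $(\phi(y) - \phi(z)) k(y - z)$, extended by $0$ on the diagonal, is bounded and continuous.

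\begin{lema}\label{lemasigma}
A subsequence of $(\sigma_n)$ converges weakly to a measure $\sigma$ such that
\begin{equation*}
\|\sigma\| = \int (\bar u - \uu) f' dx, \qquad \sigma(\R \setminus N) = 0, \qquad
T\sigma \leq 3 \ \mbox{a.e.}
\end{equation*}
\end{lema}

\noindent
{\bf Proof:} Take $\phi = 1$ in~\eqref{weak}. Since $\int (\bar u_n F_n)' = 1$, we get
$\int \sigma_n = 1 - \int f F_n' - \int f \bar u_n'$. The same computation with $(\ub_n, \uu_n)$ in place
of $(\bar b_n, \bar u_n)$ gives $0 = 1 - \int f F_n' - \int f \uu_n'$. Subtracting and integrating by
parts,
\begin{equation*}
\int \sigma_n = \int (\bar u_n - \uu_n) f' \leq 1.
\end{equation*}
For $\phi(y) = \min \{ 1, (|y|/R - 1)_+ \}$, formula~\eqref{weak} gives
$\int \phi \sigma_n \leq R^{-\alpha} + \int \phi (\rho_n + v_n)$. So $(\sigma_n)$ is tight, and the first
assertion follows.

By~\eqref{eqn}, $(T\rho_n - A_n)(T v_n - \hat A_n) = -\ub_n \bar b_n \rho_n v_n$. Inserting this
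and~\eqref{sigman} in~\eqref{defS}, we find
\begin{equation*}
\begin{split}
& S[\rho_n, v_n] + \ub_n \bar b_n \rho_n v_n + T\sigma_n \\
& \qquad = - A_n \hat A_n + [A_n T v_n - T(A_n v_n)] + [\hat A_n T\rho_n - T(\hat A_n \rho_n)].
\end{split}
\end{equation*}
As $F_n$ is nondecreasing,
$k(x - y)(A_n(x) - A_n(y)) \leq k(x - y)(f(x) - f(y)) \leq 1$. Hence the first bracket is at most $1$,
and likewise the second. Therefore
\begin{equation}\label{key}
\ub_n \bar b_n \rho_n v_n + T\sigma_n \leq 3.
\end{equation}

We have $-\ub_n \bar b_n \leq (\bar b_n - \ub_n)^2/4 \leq \delta_n (\bar b_n - \ub_n)$. So
$T\sigma_n \leq 3 + \delta_n \sigma_n$, and $T\sigma \leq 3$ in the limit. On a compact interval $J$
disjoint from $N$, the product $\ub_n \bar b_n$ is bounded below by a positive constant for large $n$.
Since $T\sigma_n$ is bounded in $L^1(J)$, inequality~\eqref{key} shows that $\int_J \rho_n v_n$ stays
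bounded. Thus $\int_J \sigma_n \leq 4\delta_n \int_J \rho_n v_n \to 0$.
\qed

\subsection{Localization.}
We now discard the far part of $\mu$ and $\nu$ in~\eqref{eqlimit} and treat it as a source term.
Where uniqueness is lost, this source has a sign, and the remaining part is a multiple of a barrier.

\begin{prop}\label{propD}
If~\eqref{D} holds, then $\bar u = \uu$ almost everywhere.
\end{prop}

\noindent
{\bf Proof:} Suppose not, so that $\sigma \neq 0$, and put $\lambda = \mu + \nu + f' dx$. By the
differentiation theorem for measures, $\sigma$-almost every $x$ satisfies
\begin{equation}\label{density}
x \in N, \qquad \liminf_{r \to 0} \frac{\sigma(B_r(x))}{\lambda(B_r(x))} > 0.
\end{equation}
By Lemma~\ref{lemasigma} and Corollary~\ref{corextract}, these points form a set of positive capacity.
By (P1), this remains true if we also require $\W[\lambda](x) < \infty$. We show that each such $x$
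belongs to $\D$, which contradicts~\eqref{D}.

Fix such a point, write $B_r = B_r(x)$, and let $\kappa > 0$ be smaller than the lower limit
in~\eqref{density}. Since $\W[\lambda](x) < \infty$, the ratio $\lambda(B_r)/r^\alpha$ is bounded and tends
to $0$ with $r$. Splitting into dyadic annuli, we deduce
\begin{equation*}
\theta(r) := \int \frac{r \, d\lambda(y)}{(r + |y - x|)^{1 + \alpha}} \to 0 \quad \mbox{as} \ r \to 0.
\end{equation*}
Note that $\lambda(B_{2r}) \leq C r^\alpha \theta(r)$. For $r \leq 1$, define
\begin{equation*}
j(r) = \int_{B_{2r}^c} k(x - y) d\mu(y) - A(x), \qquad
\hat\jmath(r) = \int_{B_{2r}^c} k(x - y) d\nu(y) - \hat A(x).
\end{equation*}
If $k(x - y)$ is replaced by $k(x' - y)$ with $x' \in B_r$, these integrals change by at most
$C\theta(r)$. By monotonicity of $f$, $F$ and $\bar u$, the oscillations of $A$ and $\hat A$ on $B_r$ are
at most $\lambda(B_{2r}) \leq C\theta(r)$. The same bound holds for the upper limits of the oscillations
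of $A_n$ and $\hat A_n$. Hence, if $\mu_r$ and $\nu_r$ denote the restrictions of $\mu$ and $\nu$ to
$B_{2r}$, equations~\eqref{eqlimit} become
\begin{equation}\label{censored}
-b\mu_r - T\mu_r = j(r) + O(\theta(r)), \qquad b\nu_r - T\nu_r = \hat\jmath(r) + O(\theta(r))
\end{equation}
in $B_r$, with errors measured in $L^\infty(B_r)$.

We claim that $J(r) := |j(r)| + |\hat\jmath(r)|$ stays away from zero. Take $\phi$ with
$\one_{B_{r/2}} \leq \phi \leq \one_{B_r}$ and Lipschitz constant $2/r$, and let $n \to \infty$
in~\eqref{weak}. On $B_{2r} \times B_{2r}$ the kernel is bounded by $C r^{-\alpha}$, so this region
contributes $O(\theta(r) \lambda(B_{2r}))$. On $B_{2r} \times B_{2r}^c$ the kernel equals
$\phi(y) k(y - z)$. On $B_{2r}^c \times B_{2r}$ it equals $\phi(z) k(z - y)$, and elsewhere it vanishes.
We obtain
\begin{equation*}
\int \phi \, d\sigma = \hat\jmath(r) \int \phi \, d\mu + j(r) \int \phi \, d\nu
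+ O(\theta(r) \lambda(B_{2r})),
\end{equation*}
and consequently
\begin{equation}\label{flux}
\sigma(B_{r/2}) \leq (J(r) + C\theta(r)) \lambda(B_{2r}).
\end{equation}

As $\lambda$ need not be doubling, we pass to a doubling scale, a standard device (see~\cite{Tolsa}).
Given $r$, let $s$ maximize $\lambda(B_s)/s^2$ over $s \in \{ r, 2r, 4r, \dots \}$. Since $f' > 0$, we have
$3/s^2 \geq \lambda(B_r)/r^2 \to \infty$, so $s \to 0$ as $r \to 0$. Moreover
$\lambda(B_{4s}) \leq 16 \lambda(B_s)$, and~\eqref{flux} at radius $2s$ gives
$J(2s) \geq \kappa/16 - C\theta(2s)$ for small $r$. On the other hand,
$\lambda(B_t) \leq (t/s)^2 \lambda(B_s)$ for every $t = 2^i r$ with $i \geq 0$. Summing over dyadic annuli,
\begin{equation*}
|J(r) - J(2s)| \leq \int_{B_{4s} \setminus B_{2r}} |y - x|^{-\alpha} d\lambda(y)
\leq C s^{-\alpha} \lambda(B_s) \to 0.
\end{equation*}
Thus $\liminf_{r \to 0} J(r) \geq \kappa/16$, as claimed.

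So for every small $r$, one of the right-hand sides in~\eqref{censored} has constant sign and modulus
at least $\kappa/40$ in $B_r$. Proposition~\ref{propweak} covers all four combinations of signs, and gives
\begin{equation*}
\min \{ \CC_+(B_r), \CC_-(B_r) \} \leq C \kappa^{-1} \lambda(B_{2r}).
\end{equation*}
Since $\W[\lambda](x) < \infty$, we conclude that $x \in \D$.
\qed

\begin{prop}\label{propB}
If~\eqref{B} holds, then $\bar u$ is continuous at $x$.
\end{prop}

\noindent
{\bf Proof:} Take $x = 0$ for simplicity, and suppose that $m = \nu(\{ 0 \}) > 0$. Let now $\nu_r$ be the
restriction of $\nu$ to $(r/2, 4r)$. By~\eqref{eqlimit},
\begin{equation*}
b\nu_r - T\nu_r = m y^{-\alpha} + T(\nu - \nu_r - m \delta_{\{0\}}) - \hat A \quad \mbox{in} \ (r, 2r),
\end{equation*}
where $\delta_{\{0\}}$ is the Dirac mass. For $y \in (r, 2r)$ and $z \notin (r/2, 4r)$ we have
$|y - z| \geq c(r + |z|)$. So the middle term is bounded by
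$C \int_{z \neq 0} (r + |z|)^{-\alpha} d\nu(z)$, which is $o(r^{-\alpha})$ by dominated convergence. Hence
$b\nu_r - T\nu_r \geq m r^{-\alpha}/4$ in $(r, 2r)$ for small $r$, and Proposition~\ref{propweak} gives
\begin{equation*}
r^{-\alpha} \CC_+((r, 2r)) \leq C m^{-1} \nu((r/2, 4r)).
\end{equation*}
The right-hand side is summable over $r = 2^{-i}$. By subadditivity,
$\sum_{i \geq 0} 2^{i\alpha} \CC_+((0, 2^{-i})) < \infty$. In $(-2r, -r)$ the main term is $-m|y|^{-\alpha}$,
and the same argument gives $\sum_{i \geq 0} 2^{i\alpha} \CC_-((-2^{-i}, 0)) < \infty$.
This contradicts~\eqref{B}.
\qed


\section{Proof of the Main Results.}
\label{proofs}

\subsection{Proof of Theorem~\ref{teo1}.}
We prove three implications.

\medskip
\noindent
{\bf Step I: The conditions are sufficient.}

By Proposition~\ref{propD}, the nondecreasing functions $\uu \leq \bar u$ agree almost everywhere. Hence
$\uu(x) \geq \lim_{y \uparrow x} \bar u(y)$. By Proposition~\ref{propB} this limit is $\bar u(x)$,
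so~\eqref{sde} is well posed at $x$.

\medskip
\noindent
{\bf Step II: Condition~\eqref{B} is necessary.}

Take $x = 0$. Suppose that~\eqref{sde} is well posed at $0$, with solution $X$, and that~\eqref{B}
fails. Then the numbers $\gamma_i = 2^{i\alpha} \CC_+((0, 2^{2 - i}))$, $i \geq 0$, are summable.

By Proposition~\ref{proppassage}, the solution with drift $\bar b_n$ started in $[2^{-i}, 2^{1 - i})$
leaves $(2^{-1 - i}, 2^{1 - i})$ in finite time, and does so to the left with probability at most
$C\gamma_i$. An exit to the right takes it to a dyadic interval of smaller index. Fix $i_0$ with
$C \sum_{i \geq i_0} \gamma_i \leq 1/4$, and put $R = 2^{1 - i_0}$. By the strong Markov property, for
$n \geq i_0$ the process $X^{\bar b_n}(2^{-n})$ stays positive until it reaches $[R, \infty)$, with
probability at least $3/4$. So, with probability at least $3/4$, this happens for infinitely many $n$.

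These processes converge locally uniformly to $X$. Let $\tau > 0$ be the first time at which
$|X| \geq R/2$. We conclude that $X \geq 0$ on $[0, \tau)$ with probability at least $3/4$. By reflection,
if $i_0$ was chosen large enough, also $X \leq 0$ on $[0, \tau)$ with probability at least $3/4$. Then $X$
vanishes on $[0, \tau)$ with positive probability. This is impossible, because $Z$ jumps in every
interval of time.

\medskip
\noindent
{\bf Step III: Condition~\eqref{D} is necessary.}

Suppose that~\eqref{sde} is well posed at some $x$, with solution $X$. We first check that
$U = \{ \uu < \bar u \}$ is Lebesgue null. Let $\tau$ be the time of the first jump of $Z$ of modulus
larger than $\epsilon$. The process $Z_{\tau + \cdot} - Z_\tau$ is a copy of $Z$ independent of $X_\tau$. So
$\PP(X_\tau \in U) = 0$, since otherwise $X$ could be continued after $\tau$ in two ways with positive
probability. The jump at $\tau$ is independent of $X_{\tau-}$ and has a positive density on
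$\{ |z| > \epsilon \}$. Hence $U \setminus [a - \epsilon, a + \epsilon]$ is null for some $a \in \R$. As
$\epsilon$ is arbitrary, $|U| = 0$.

We now prove that, for all $y_0 \in \R$ and $r > 0$,
\begin{equation}\label{vitushkin}
\Capa(N \cap B_r(y_0)) \leq C \min \{ \CC_+(B_{5r}(y_0)), \CC_-(B_{5r}(y_0)) \}.
\end{equation}
By (P2) with $E = N$, this implies~\eqref{D}. By translation and reflection, it is enough to take
$y_0 = 0$ and to obtain the bound with $H = \CC_+(B_{5r}(0))$. By~\eqref{upper}, we may assume that
$H r^{-\alpha}$ is smaller than a constant of our choice.

Pick $y \in (-3r, -2r) \setminus U$, and apply Proposition~\ref{proppassage} in $(-4r, 4r)$. By Markov's
inequality, there is $t = CH$ such that, for every $n$, the process $X^{\bar b_n}(y)$ reaches
$[4r, \infty)$ by time $t$ with probability at least $1/2$. As $y \notin U$, the difference
$X^{\bar b_n}(y) - X^{\ub_n}(y)$ tends to $0$ uniformly on $[0, t]$, almost surely. So we can fix $n$ such
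that the entrance time $\tau'$ of $Y = X^{\ub_n}(y)$ into $[2r, \infty)$ satisfies
$\PP(\tau' \leq t) \geq 1/3$.

Let $\lambda$ be a measure concentrated on $N \cap B_r(0)$ with $\W[\lambda] \leq 1$. For small $\epsilon$,
the function $w = \lambda * \eta_\epsilon$ is supported in $(-2r, 2r) \cap \{ \ub_n < 0 \}$. Take $h$ from
Lemma~\ref{lemah} with $e = 1$, and put $\phi(z) = \int_{-\infty}^z wh$. Then
\begin{equation*}
\ub_n \phi' + \I[\phi] \leq - T(wh) = 1 - h \leq 1 \quad \mbox{in} \ \R.
\end{equation*}
Moreover $\phi \geq 0$, $\phi(y) = 0$, and $\phi \geq c \|\lambda\|$ on $[2r, \infty)$. Dynkin's formula gives
\begin{equation*}
c \|\lambda\| / 3 \leq \E \phi(Y_{\min \{ \tau', t \}}) \leq t = CH.
\end{equation*}
The supremum over $\lambda$ yields~\eqref{vitushkin}.
\qed

\subsection{Proof of the Corollaries.}
We start with two observations on~\eqref{B}. First, by~\eqref{lower}, it holds whenever $b$ does not
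take both signs near $x$, and in particular when $b(x) \neq 0$. Second, let $\omega \geq 0$ be
nondecreasing, and consider
\begin{equation*}
M_1 = \int_0^1 \frac{dr}{r^\alpha \omega(r)}, \qquad
M_2 = \int_0^1 \CC_+((x, x + r)) \frac{dr}{r^{1 + \alpha}}.
\end{equation*}
If $b(x + r) \geq \omega(r)$ on $(0,1)$, then $M_2 \leq M_1/\alpha$ by~\eqref{upper} and Fubini's theorem.
If $b(x + r) \leq \omega(r)$ on $(0,1)$, then~\eqref{lower} gives
$M_2 \geq c \sum_{i \geq 1} \min \{ 1, r_i^{1 - \alpha}/\omega(r_i) \}$ with $r_i = 2^{-i}$, so $M_1 = \infty$
implies $M_2 = \infty$. The reflected statements hold to the left of $x$.

\medskip
\noindent
{\bf Proof of Corollary~\ref{cor1}:} Condition~\eqref{B} holds at every point. By~\eqref{upper} and
(P1), applied to $1/b$ on bounded intervals, $N \setminus \D$ has zero capacity. So~\eqref{D} is
equivalent to $\Capa(N) = 0$.
\qed

\medskip
\noindent
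{\bf Proof of Corollary~\ref{cor2}:} The set $N$ is an interval, possibly empty or a single point.
By~\eqref{lower} its interior does not meet $\D$, so~\eqref{D} holds. For $x \in N$, we apply the second
observation on each side, with $\omega(r) = |b(x \pm r)|$.
\qed

\medskip
\noindent
{\bf Proof of Corollary~\ref{cor3}:} The last assertion follows from Corollary~\ref{cor2}. If the
integral diverges, the two observations give~\eqref{B} at every point. By (P2), it remains to show that
$\Capa(N \cap I) \leq \CC_\pm(I)$ for each bounded open interval $I$.

Let $\lambda$ be supported in a compact subset of $N \cap I$, with $\W[\lambda] \leq 1$. With
$d = \dist(\cdot, N)$, the functions $\lambda_i(y) = \lambda(B_{r_i}(y))/(2r_i)$ satisfy
$\W[\lambda_i] \leq 1$ and $\lambda_i \leq C r_i^{\alpha - 1} \one_{\{ d < r_i \}}$. Put
\begin{equation*}
m_i = r_i^{1 - \alpha} \big( \omega(r_i)^{-1} - \omega(r_{i - 1})^{-1} \big) \geq 0, \quad i \geq 1.
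\end{equation*}
Since $\sum r_i^{1 - \alpha}/\omega(r_i) = \infty$, summation by parts gives $\sum m_i = \infty$. Let
$M = \sum_{i = i_0}^{i_1} m_i$ and $\rho = M^{-1} \sum_{i = i_0}^{i_1} m_i \lambda_i$, where $i_0$ is so large
that $\rho$ is supported in $I$. Then $\int \rho = \|\lambda\|$, and $\W[\rho] \leq 1$ by convexity. Finally,
by telescoping,
\begin{equation*}
|b| \rho \leq \frac{C \omega(d)}{M} \sum_{i_0 \leq i \leq i_1, \ r_i > d}
\big( \omega(r_i)^{-1} - \omega(r_{i - 1})^{-1} \big) \leq \frac{C}{M}.
\end{equation*}
For large $i_1$, the function $\rho$ is therefore admissible for both $\CC_+(I)$ and $\CC_-(I)$.
\qed


\section{Remarks and Comments.}
\label{remarks}

The square in the definition of $\D$ is visible in simple examples. Let $K$ be a symmetric Cantor set
whose $i$-th generation consists of $2^i$ intervals of length $\ell_i$, where
$2^i \ell_i^\alpha = i^\kappa$ for large $i$. Take $b = \min \{ 1, \dist(\cdot, K)^\gamma \}$ with
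$0 < \gamma < 1 - \alpha$. Then $1/b$ is locally integrable, because
$\sum 2^i \ell_i^{1 - \gamma} < \infty$. By~\cite[Section 5.3]{AH}, $\Capa(K) > 0$ if and only if
$\sum (2^i \ell_i^\alpha)^{-2} < \infty$. So Corollary~\ref{cor1} gives uniqueness at every point when
$\kappa \leq 1/2$, and at no point when $\kappa > 1/2$. All these drifts have the same H\"older exponent,
and all their zero sets have dimension $\alpha$. Since~\eqref{B} holds everywhere, the nonuniqueness here
is of a different kind from the example of~\cite{TTW}.

The proof gives a dichotomy. If~\eqref{D} fails, then uniqueness fails at every point. If~\eqref{D}
holds, it can fail only at the countably many jumps of $\bar u$. It also shows that~\eqref{D} is
equivalent to the uniform estimate~\eqref{vitushkin}, in analogy with the instability of capacity in
approximation theory (see~\cite[Chapter 11]{AH}).

There is also a consequence in the language of~\cite{Topp}. Being monotone limits of classical
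solutions, $\bar u$ is an upper semicontinuous viscosity subsolution and $\uu$ is a lower semicontinuous
viscosity supersolution of $u - \I[u] - bu' = f$ in $\R$. Therefore strong comparison for this equation
fails as soon as~\eqref{D} fails, or~\eqref{B} fails at one point.

Our argument uses the order of the line, the antisymmetry of $k$ and the positivity in
Lemma~\ref{lemaS}. We make no claim for higher dimensions, time dependent drifts or nonsymmetric noise.


\section{Appendix.}

\subsection{Proof of Lemma~\ref{resolvent}.}
The monotonicity follows from comparison for ordinary differential equations, and the limits at
infinity from $|X^\beta_t(x) - x - Z_t| \leq t \|\beta\|_\infty$.

Let $P_t g(x) = \E g(X^\beta_t(x))$ and $L = \|\beta'\|_\infty$. Differentiating the flow, we see that
$P_t f \in C^1_b$ and $|(P_t f)'| \leq e^{Lt}$. By Zhang's gradient estimate~\cite[Theorem 1.1]{Zhang},
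which holds for all $\alpha \in (0,2)$,
\begin{equation*}
\|(P_1 g)'\|_\infty \leq C e^{L} \|g\|_\infty \quad \mbox{for} \ g \in C^1_b.
\end{equation*}
Taking $g = P_{t - 1} f$ for $t \geq 1$ shows that $(P_t f)'$ is bounded uniformly in $t$. Hence
$R_\beta \in C^1_b$, and $R_\beta' \geq 0$ has integral $1$. By the Markov property,
\begin{equation*}
R_\beta = \int_0^t e^{-s} P_s f \, ds + e^{-t} P_t R_\beta.
\end{equation*}
Differentiating at $t = 0$ with Dynkin's formula gives $R_\beta - \beta R_\beta' - \I[R_\beta] = f$.
By~\eqref{IT}, this is the stated equation.
\qed


\end{document}
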